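\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Lie}{{\sf L}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}

\begin{document}

\title{Steady Ricci Solitons from Ricci-flat Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every nondegenerate Ricci-flat metric which is asymptotically conical, or asymptotically locally conical, is a limit of complete non-trivial steady gradient Ricci solitons on the same manifold. The solitons have paraboloid or cigar-paraboloid ends. No symmetry, special holonomy or stability is assumed. As applications we obtain non-K\"ahler noncollapsed steady solitons on cotangent bundles of spheres, on small resolutions and on Milnor fibres, including solitons whose level sets at infinity are exotic spheres.
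\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{\bf Introduction}

This article concerns the relation between Ricci-flat metrics and steady Ricci solitons. A {\em steady gradient Ricci soliton} is a complete metric $g$ together with a function $u$, the {\em potential}, such that
\begin{equation}\label{soliton}
\ric(g)+\Hess(u)=0.
\end{equation}
The quantity $R+|\nabla u|^2$ is then constant, where $R$ is the scalar curvature. Ricci-flat metrics are the trivial solutions. Non-trivial solutions which are $\kappa$-noncollapsed are candidates for singularity models of the Ricci flow.

Most known non-K\"ahler examples come from ordinary differential equations. They include the Bryant solitons \cite{Bry}, the warped products of Ivey \cite{Iv} and Dancer--Wang \cite{DW}, and the solitons on vector bundles in \cite{St}, \cite{Ap}, \cite{Wi} and \cite{Chi}. Lai's flying wings \cite{La} are of a different kind, and their construction relies on positive curvature.

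In \cite{BDGW} Buzano, Dancer, Gallaugher and Wang constructed two families of metrics on the product of $\R^2$ with positive Einstein manifolds. One family is Ricci-flat and asymptotically locally conical (ALC), so that the end resembles a circle of fixed length over a cone. The other consists of steady solitons, and the cone is replaced by a paraboloid. They also found numerical solitons on bundles over $\mathbb{HP}^m$ on which Ricci-flat metrics had been studied earlier; see \cite{Wi} and \cite{Chi} for existence proofs in that setting. In these works the two kinds of metric occur together because the Ricci-flat trajectories lie on the boundary of the soliton region of a finite-dimensional phase space.

We prove that this pairing holds with no symmetry at all (Theorem \ref{mainthm}). {\em Every nondegenerate ALC Ricci-flat manifold carries, for each small $\epsilon>0$, a non-trivial steady gradient soliton with $R+|\nabla u|^2=\epsilon^2$ and a cigar-paraboloid end, and these solitons converge to the Ricci-flat metric as $\epsilon\to0$.} The end may have any number of flat directions. When it has none, so that the Ricci-flat metric is asymptotically conical (AC), the solitons are $\kappa$-noncollapsed and non-K\"ahler.

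Nondegeneracy excludes only those infinitesimal Ricci-flat deformations which decay essentially as fast as the Green's function. The metric may have a large moduli space, and both it and the Einstein link of its cone may be unstable. The link need not be rigid. The hypothesis cannot simply be omitted (Remark \ref{sharp}). We do not treat the degenerate case, nor the uniqueness of the solitons.

For metrics with special holonomy, nondegeneracy follows from topological and Hodge-theoretic conditions. The existence theory for Calabi--Yau and $G_2$ metrics thus becomes a source of steady solitons. In \S5 we obtain noncollapsed solitons on $T^*S^m$ $(m\ge3)$, on $T^*\C\mathbb{P}^l$ $(l\ge2)$, on infinitely many six-dimensional small resolutions, and on many Brieskorn Milnor fibres. In every large dimension divisible by $4$ there is an example whose level sets at infinity are exotic spheres (Corollary \ref{exotic}). We also obtain cigar-paraboloid solitons on infinitely many of the $7$-manifolds of Foscolo, Haskins and Nordstr\"om \cite{FHN}.

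The proof glues the Ricci-flat manifold into the singular tip of a Bryant soliton whose round sphere has been replaced by the link. The closest earlier construction is that of Biquard and Macbeth \cite{BM}, who glued K\"ahler ALE spaces into quotients of Cao's soliton; see also \cite{CD}. The equation there is scalar and the solitons are collapsed. Outside the K\"ahler category such gluing problems are in general obstructed \cite{Bi}, \cite{DO}. Our main point is that the singular Bryant soliton contributes no obstruction, whatever the link. This is a vanishing theorem for the adjoint of the linearised equation, proved in \S2. In \S3 we deduce a uniform linear estimate by blow-up and duality, and in \S4 we solve the soliton equation.

\section{\bf Generalities on ALC metrics and Bryant solitons}

Given a metric $g$ and a function $u$ we write $\Delta_u=\Delta-\nabla_{\nabla u}$, where $\Delta=\tr\nabla^2$. On symmetric $2$-tensors we set
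\[
P\eta=\Delta_u\eta+2\Rm(\eta),\qquad \dv_u\eta=\dv\eta-\eta(\nabla u,\cdot),
\]
with the convention $\Rm(g)=\ric$. The operator $P$ is formally self-adjoint for $d\mu=e^{-u}dV$.

The cross-section of our ends will be a closed connected manifold $Y$ of dimension $n+q$, where $n\ge2$ and $q\ge0$. It carries commuting vector fields $T_1,\dots,T_q$, one-forms $\theta^a$ with $\theta^a(T_b)=\delta^a_b$, and a symmetric tensor $h\ge0$ whose kernel is spanned by the $T_a$. A tensor is called {\em invariant} if it is preserved by the $T_a$. We assume that $h$ and the $\theta^a$ are invariant, and that the metric induced by $h$ on local orbit spaces satisfies
\[
\ric(h)=(n-1)h .
\]
If $q=0$ then $(Y,h)$ is just an Einstein manifold. For $q>0$ the main example is a principal torus bundle over an Einstein manifold, but the orbits need not be closed. Integrals over $Y$ refer to the metric $h+\theta^2$, where $\theta^2=\sum_a(\theta^a)^2$. The orbits are totally geodesic for this metric, so invariant horizontal tensors can be integrated by parts as on a closed Einstein manifold.

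\begin{defn}\label{defALC}
A complete connected Ricci-flat manifold $(M,g_0)$ is {\em ALC} if the complement of a compact set is identified with $(2,\infty)\times Y$ so that, for some $\nu\in(0,1]$ and all $j\ge0$,
\[
\big|\nabla^j\big(g_0-(dr^2+r^2h+\theta^2)\big)\big|=O(r^{-\nu-j}).
\]
It is {\em AC} if $q=0$. It is {\em nondegenerate} if there is $\delta>0$ such that every trace-free, divergence-free solution of
\[
\Delta\eta+2\Rm(\eta)=0,\qquad |\eta|=O(r^{1-n+\delta}),
\]
vanishes.
\end{defn}

We extend $r$ to a smooth function $M\to[1,\infty)$ which is at most $2$ on the compact set.

Let $dr^2+\phi(r)^2g_{S^n}$, with potential $u(r)$, be the Bryant soliton on $\R^{n+1}$. We normalise it by $R+(u')^2=1$ and $u(0)=0$. Its radial and tangential sectional curvatures
\[
K_1=-\frac{\phi''}{\phi},\qquad K_2=\frac{1-(\phi')^2}{\phi^2}
\]
are positive, and $0<\phi'\le1$. As $r\to\infty$ we have $u'\to-1$, $\phi^2\sim2(n-1)r$ and $|\nabla^j\Rm|=O(\phi^{-2-j})$. See \cite{Bry} and \cite[Chapter 1]{Cetc}; the derivative bounds follow from Shi's estimates. Put
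\[
H=\frac{\phi'}{\phi},\qquad \xi=nH-u',\qquad \rho=K_1+(n-1)K_2 .
\]
Thus $\xi$ is the generalised mean curvature of \cite{BDGW}, and $\rho$ is the tangential Ricci curvature. The soliton equations read
\begin{equation}\label{bryant}
-u''=nK_1,\qquad -u'H=\rho ,
\end{equation}
and $R=n\rho+nK_1$.

\begin{lemma}\label{ineq}
We have $K_1\le K_2\le\frac1{n(n-1)}$ and $\phi\phi'\le n$. If $n\ge4$ then also $K_1\le H^2$.
\end{lemma}

\begin{proof}
From the definitions, $H'=-K_1-H^2$ and $K_2'=-2H(K_2-K_1)$. Differentiating the second equation of (\ref{bryant}) gives $K_1'=u'K_1+(n-1)H(K_2-K_1)$. Hence
\begin{align*}
\big(\phi^{n+1}(K_2-K_1)\big)'&=-\phi^{n+1}u'K_1>0,\\
(H^2-K_1)'&=(u'-2H)(H^2-K_1)+(n-4)HK_1 .
\end{align*}
The first identity gives $K_1\le K_2$. As $H^2-K_1>0$ near $r=0$, the second gives $K_1\le H^2$ when $n\ge4$. Also $n(n-1)K_2\le R\le1$. Finally $\xi'=-nH^2$ and $\xi\to1$, so $\xi\ge1$. Therefore
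\[
\phi\phi'\le\phi^2\xi H=\phi^2(\rho+nH^2)\le n\phi^2(K_2+H^2)=n.\qedhere
\]
\end{proof}

\section{\bf Singular warped products}

On local orbit spaces in $(0,\infty)\times Y$ the metric $dr^2+\phi^2h$ solves (\ref{soliton}) with the potential $u$. In this section $P$ denotes the operator of the local product of this soliton with flat $\R^q$, acting on invariant tensors. The {\em horizontal part} of a tensor is its component along the first factor, which includes $\partial_r$.

Let $e_i$ be a local invariant $h$-orthonormal frame of $\bigcap_a\ker\theta^a$. Using the frame $\partial_r,\ \phi^{-1}e_i,\ T_a$, we regard a symmetric $2$-tensor as an $r$-dependent section of a fixed Euclidean vector bundle over $Y$. Then
\begin{equation}\label{sep}
P=\partial_r^2+\xi\,\partial_r-\phi^{-2}\A_{\phi'},
\end{equation}
where $\A_s$ is an operator on $Y$ which depends polynomially on $s$. It is the restriction of a self-adjoint operator of Laplace type to invariant sections, so its spectrum is discrete and bounded below. The operator $\A_1$ belongs to the Ricci-flat cone, and $\A_0=-\Delta_h-2\Rm_h$ belongs to the cylinder.

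We now fix $\beta>0$ with $2\beta<\min(\nu,\delta)$, so small that
\begin{gather}
\text{no $\gamma$ with $\gamma(\gamma+n-1)\in{\rm Spec}\,\A_1$ satisfies }1-n<{\rm Re}\,\gamma\le1-n+2\beta,\label{B1}\\
\A_0\text{ has no eigenvalue in }[-2(n-1)\beta,0).\label{B2}
\end{gather}

\begin{prop}\label{vanish}
Let $\eta$ be an invariant solution of $P\eta=0$ on $(0,\infty)\times Y$ whose horizontal part is annihilated by $\dv_u$. Suppose that
\[
|\eta|=O(r^{1-n+\beta/2})\ \text{ as }r\to0,\qquad |\eta|=O(e^u\phi^{-n+2\beta})\ \text{ as }r\to\infty .
\]
Then $\eta=0$.
\end{prop}

\begin{proof}
We first construct a barrier. We have $(\Delta_u+2\rho)e^u=(2\rho-R)e^u<0$. Also $(\Delta_u+2\rho)r^{1-n+\beta/4}<0$ for small $r$. Cut the latter function off at a small radius and add a small multiple of it to $e^u$. This gives $\Psi>0$ with
\[
(\Delta_u+2\rho)\Psi<0,
\]
which equals $e^u$ for large $r$ and is comparable to $r^{1-n+\beta/4}$ for small $r$. The maximum principle applied to $z/\Psi$ yields the following.

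\smallskip
$(*)$ {\em If $z\ge0$ is invariant and locally Lipschitz, $(\Delta_u+2\rho)z\ge0$ weakly, and $z=o(\Psi)$ at both ends, then $z=0$.}
\smallskip

The components of $\eta$ involving $\R^q$ are annihilated by $\Delta_u$, so they vanish by Kato's inequality and $(*)$. From now on $\eta$ is horizontal.

\medskip
\noindent{\em Step 1: links of constant curvature.} Here we use the tensor maximum principle, as in \cite{Br}. The metric $g=dr^2+\phi^2h$ has positive sectional curvature, and $\ric\le\rho g$ by Lemma \ref{ineq}. So $P(\Psi g)<0$. If $\eta\neq0$ then, after a change of sign, there is $\lambda>0$ such that $S=\lambda\Psi g-\eta$ is nonnegative and has a null vector $e$ at some point. There $(\Delta_uS)(e,e)\ge0$ and $\Rm(S)(e,e)\ge0$, which contradicts $PS<0$.

This settles the cases $n=2,3$. From now on $n\ge4$.

\medskip
\noindent{\em Step 2: the scalar components.} Write $a=\eta(\partial_r,\partial_r)$, let $b$ be the tangential part of $\eta(\partial_r,\cdot)$, and let $c$ be the tangential part of $\eta$. Let $D$ and $\dv$ refer to the level sets of $r$, and put $\mathcal L=\partial_r^2+\xi\partial_r+\tr D^2$. For unit tangential directions,
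\begin{gather*}
(\nabla_i\eta)_{rr}=D_ia-2Hb_i,\qquad (\nabla_i\eta)_{rj}=D_ib_j+H(a\delta_{ij}-c_{ij}),\\
(\nabla_i\eta)_{jl}=D_ic_{jl}+H(\delta_{ij}b_l+\delta_{il}b_j).
\end{gather*}
So the radial and mixed components of $P\eta=0$ are
\begin{align}
\mathcal La-4H\dv b+2H^2(\tr c-na)+2K_1\tr c&=0,\label{eqa}\\
\mathcal Lb+2H(Da-\dv c)-(n+3)H^2b-2K_1b&=0,\label{eqb}
\end{align}
and the divergence condition is
\begin{equation}\label{eqdiv}
a'+\xi a-H\tr c+\dv b=0,\qquad b'+(\xi+H)b+\dv c=0 .
\end{equation}
Put $\tau=\tr\eta=a+\tr c$ and $\tilde a=\phi^2a$. We eliminate $\dv b$ from (\ref{eqa}), and we take the trace of $P\eta=0$. Using $\xi H-nH^2=\rho$, we obtain the closed system
\begin{equation}\label{system}
(\mathcal L+2\rho)\tilde a=2\phi^2(H^2-K_1)\,\tau,\qquad
(\mathcal L+2\rho)\tau=\frac{2(n-1)(K_2-K_1)}{\phi^2}\,\tilde a .
\end{equation}
The Weyl curvature of $h$ does not appear in it.

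The averages of $a$ and $\tr c$ over $Y$ define a rotationally symmetric tensor on the smooth Bryant soliton. Averaging (\ref{eqa}) and the trace equation shows that this tensor lies in the kernel of $P$, so it vanishes by Step 1. Hence $\tilde a$ and $\tau$ have mean zero on each level set. On such functions $-\tr D^2\ge n\phi^{-2}$, by Lichnerowicz's estimate. By Lemma \ref{ineq} the coefficients on the right of (\ref{system}) lie in $[0,2n^2\phi^{-2}]$ and $[0,\frac2n\phi^{-2}]$ respectively. Let $\|\cdot\|$ be the $L^2(Y)$ norm and set $z=\|\tau\|+\frac2{n^2}\|\tilde a\|$. Then, weakly,
\[
(\Delta_u+2\rho)z\ge\frac1{\phi^2}\Big(n\|\tau\|-\frac2n\|\tilde a\|+\frac2n\|\tilde a\|-4\|\tau\|\Big)\ge0 .
\]
At infinity $z=O(e^u\phi^{2-n+2\beta})=o(\Psi)$. So $(*)$ gives $a=\tr c=0$.

\medskip
\noindent{\em Step 3: the mixed component.} Now (\ref{eqdiv}) gives $\dv b=0$. Eliminating $\dv c$ from (\ref{eqb}), we find that $\tilde b=\phi b$ satisfies
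\[
\mathcal L\tilde b+\frac{n-1-n(\phi')^2}{\phi^2}\,\tilde b=0 .
\]
On coclosed one-forms $-\tr D^2\ge(n-1)\phi^{-2}$, as one sees by integrating the square of the symmetrised derivative. So $\Delta_u\|\tilde b\|\ge0$, and $b=0$ by $(*)$.

\medskip
\noindent{\em Step 4: the tangential component.} What remains is $c''+\xi c'=\phi^{-2}\A_0c$. The coefficient $z(r)$ of $c$ along an eigensection with eigenvalue $\alpha$ satisfies $\Delta_uz=\alpha\phi^{-2}z$. If $\alpha\ge0$ then $(*)$ applies to $|z|$.

Suppose that $\alpha<0$ and $z\not\equiv0$. Since $\Delta_ue^{u/2}\le-\frac14e^{u/2}$, Sturm comparison shows that $z$ has constant sign for large $r$, say $z>0$. Put $w=\phi^ne^{-u}$ and $F=-wz'$, so that
\[
F'=|\alpha|\phi^{-2}wz .
\]
Thus $F$ is eventually increasing. It is eventually positive, because $z\to0$. As $w'/w=\xi\to1$,
\[
wz=w\int_r^\infty\frac Fw\ge(1-o(1))F .
\]
So $F'\ge(1-o(1))\frac{|\alpha|}{2(n-1)r}F$. By (\ref{B2}), $F$ and hence $wz$ grow faster than $r^\beta$. But $wz=O(r^\beta)$ by hypothesis. This contradiction shows that $c=0$.
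\end{proof}

\section{\bf The linearised equation}

Let $(M,g_0)$ be ALC and nondegenerate. In this section $\epsilon>0$ is small and constants are independent of $\epsilon$. Put
\[
\sigma=\epsilon^{-1}\phi(\epsilon r).
\]
This function is comparable to $\min(r,\sqrt{r/\epsilon})$. Let $\chi$ be a fixed cutoff function of $\epsilon^{1/2}r$, equal to $0$ for $r\le\epsilon^{-1/2}$ and to $1$ for $r\ge2\epsilon^{-1/2}$. Our approximate soliton is
\[
\bar g=(1-\chi)g_0+\chi\,(dr^2+\sigma^2h+\theta^2),\qquad \bar u=\chi\,u(\epsilon r).
\]
From now on $P$, $d\mu$ and all norms refer to $(\bar g,\bar u)$.

Near a point of the end where $r=r_0$ and $\sigma=\sigma_0$, we use the following coordinates: $x=(r-r_0)/\sigma_0$, coordinates of fixed size on a transversal to the orbits in $Y$, and the flow parameters of the $\sigma_0T_a$. They define a local diffeomorphism from a box of fixed size. On this box $\sigma_0^{-2}\bar g$ is uniformly equivalent to the Euclidean metric, with uniformly bounded derivatives. On the compact part of $M$ we use a fixed finite atlas. Let $\|\cdot\|_{j,\gamma}$ be the supremum over these charts of $\sigma_0^\gamma$ times the $C^{j,1/2}$ norm of the orthonormal components of a tensor.

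Let $E=\ric(\bar g)+\Hess(\bar u)$. It vanishes for $r\le\epsilon^{-1/2}$. In the cutoff region $\sigma/r-1$ and $\bar u$ are $O(\epsilon)$, so $E=O(\sigma^{-2-\nu})$ there. Beyond that region $E$ comes only from the curvature forms $d\theta^a$. These have norm $O(\sigma^{-2})$ and annihilate $\nabla\bar u$, so O'Neill's formulas give $E=O(\sigma^{-3})$. The same bounds hold for scaled derivatives. Hence
\begin{equation}\label{error}
\|E\|_{0,2+\beta}\le C\epsilon^{(\nu-\beta)/2}.
\end{equation}

For integers $j\ge0$ consider the shells $\Omega_j=\{|\log\sigma-j|\le1\}$ and $\Omega_j'=\{|\log\sigma-j|<2\}$. On each of them $r$ and $\sigma$ vary by bounded factors, and the volume is comparable to $r\sigma^n$. We write
\[
P^*=e^{-\bar u}Pe^{\bar u}=\Delta+\nabla_{\nabla\bar u}+\Delta\bar u+2\Rm .
\]

\begin{lemma}\label{local}
{\rm(i)} In any chart centred in $\Omega_j$, the $C^{2,1/2}$ norm of a tensor $k$ is at most
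\[
C\Big(e^{-\beta j}\|Pk\|_{0,2+\beta}+\frac1{{\rm Vol}\,\Omega_j'}\int_{\Omega_j'}|k|\,dV\Big).
\]
{\rm(ii)} If $|k|+\sigma^2|P^*k|\le1$ on $\Omega_j'$, then $\sigma|\nabla k|\le C$ on $\Omega_j$. On the part of $\Omega_j$ in the end, the components of $k$ are uniformly H\"older continuous functions of $(\log r,y)\in\R\times Y$.
\end{lemma}

\begin{proof}
Where $\epsilon r$ is bounded, $\sigma|\nabla\bar u|$ is bounded, and these are interior elliptic estimates. Note that the flows of the $T_a$ preserve the volume of $Y$. So an average over the $Y$-variables of a chart is bounded by a constant times the average over $Y$.

Where $\epsilon r_0$ is large, put $\Lambda=\epsilon\sigma_0$, which is comparable to $r_0/\sigma_0$. On $r_0/2\le r\le2r_0$ the function $\sigma_0\bar u'+\Lambda$ is bounded together with its $x$-derivatives. Thus
\[
\sigma_0^2P=L+\Lambda\partial_x ,
\]
where $L$ is uniformly elliptic, with scalar principal part and uniformly smooth coefficients. The substitution $x\mapsto x-\Lambda t$ turns this operator into $L_t-\partial_t$, on a time interval of fixed length. The coefficients of $L_t$ are uniformly smooth in the space variables. Its leading coefficients are uniformly Lipschitz in $t$, because $\Lambda\,d\sigma/dr$ is bounded by Lemma \ref{ineq}.

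The interior $W^{2,1}_p$ estimates \cite{Li} therefore apply. So do the Schauder estimates of \cite{Bra}, which bound spatial $C^{2,1/2}$ norms when the data are bounded in time with values in $C^{1/2}$. The space-time average of $|k|$ is bounded by a constant times its average over $\Omega_j'$. This proves (i).

For (ii) we reverse the sign of $\Lambda$ and use the $W^{2,1}_p$ estimates with $p$ large. H\"older continuity in $t$ is then H\"older continuity in $\log r$.
\end{proof}

To obtain the divergence condition of Proposition \ref{vanish}, we allow a compactly supported change of the soliton vector field. Consider the smooth invariant vector fields on $(0,\infty)\times Y$ which have compact support and are annihilated by the $\theta^a$. Fix a sequence $V_1,V_2,\dots$ of them with dense span. Let $V_l^\epsilon$ be $\epsilon^2$ times the pullback of $V_l$ by $(r,y)\mapsto(\epsilon r,y)$. For fixed $l$ and small $\epsilon$ this is a vector field on $M$ of size $O(\epsilon)$, supported where $\sigma$ is comparable to $1/\epsilon$. Put
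\[
\ell_l(\eta)=\int_M\langle\eta,\Lie_{V_l^\epsilon}\bar g\rangle\,d\mu,\qquad W=r\sigma^{n-2}e^{-\bar u}.
\]
We call a positive locally Lipschitz function $\omega(\sigma)$ {\em admissible} if $-\frac{3\beta}2\le\frac{d\log\omega}{d\log\sigma}\le-\frac\beta2$.

\begin{prop}\label{adjoint}
There are $J$ and $C$ such that, for all small $\epsilon$, all admissible $\omega$ and all smooth compactly supported $\eta$,
\[
\sup_M\,\omega W|\eta|\le C\Big(\sup_M\,\omega W\sigma^2|P\eta|+\omega(1/\epsilon)\sum_{l\le J}|\ell_l(\eta)|\Big).
\]
\end{prop}

\begin{proof}
If not, there are $\epsilon_i\to0$, $\omega_i$ and $\eta_i$ for which the left side equals $1$, while the bracket with $J=i$ tends to $0$. Let the supremum on the left be attained where $r=r_i$ and $\sigma=\sigma_i$. Admissibility gives
\begin{equation}\label{growth}
\frac{\omega_i(\sigma_i)}{\omega_i(\sigma)}\le\max\big\{(\sigma/\sigma_i)^{\beta/2},\,(\sigma/\sigma_i)^{3\beta/2}\big\}.
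\end{equation}
Multiply $e^{-\bar u}\eta_i$ by a constant so that it has norm $1$ at the chosen point. By Lemma \ref{local}(ii) a subsequence converges locally uniformly to a nonzero limit. If $r_i$ is bounded, the convergence takes place on $M$. If $r_i\to\infty$, it takes place in the variables $(r/r_i,y)$. In that case the derivatives along the $T_a$ are $O(1/\sigma_i)$, so the limit is invariant. The terms of $\sigma^2P$ involving $d\theta^a$ also tend to zero. After passing to a further subsequence there are four cases.

\smallskip
(a) {\em $r_i$ is bounded.} We obtain a solution of $\Delta\eta+2\Rm(\eta)=0$ on $(M,g_0)$ with $|\eta|=O(r^{1-n+3\beta/2})$. As $g_0$ is Ricci-flat, $\tr\eta$ and $\dv\eta$ are annihilated by $\Delta$. They decay, so they vanish by the maximum principle. This contradicts nondegeneracy.

\smallskip
(b) {\em $r_i\to\infty$ and $\epsilon_ir_i\to0$.} We obtain a solution of
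\[
\eta''+\frac nr\eta'=\frac1{r^2}\A_1\eta,\qquad |\eta|\le Cr^{1-n}\max(r^{\beta/2},r^{3\beta/2}),
\]
on $(0,\infty)\times Y$. Expanding in eigensections and using (\ref{B1}) gives $\eta=0$.

\smallskip
(c) {\em $\epsilon_ir_i$ has a finite positive limit.} In the variable $\epsilon_ir$ we obtain a solution of the equation $P\eta=0$ of \S2. By (\ref{growth}) it satisfies the bounds of Proposition \ref{vanish}. The normalising factor of $\eta_i$ is comparable to $\omega_i(1/\epsilon_i)\epsilon_i^{1-n}$. So the conditions $\omega_i(1/\epsilon_i)\ell_l(\eta_i)\to0$ say that the horizontal part of $\eta$ is orthogonal, for the weighted measure, to $\Lie_{V_l}(dr^2+\phi^2h)$ for every $l$. It is therefore annihilated by $\dv_u$, and Proposition \ref{vanish} gives $\eta=0$.

\smallskip
(d) {\em $\epsilon_ir_i\to\infty$.} Put $\kappa=\sigma^ne^{-\bar u}\eta_i$ and $\bar\xi=\epsilon_i\xi(\epsilon_ir)$. Conjugating the rescaled operator (\ref{sep}) gives the expression
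\[
\kappa''-(\bar\xi\kappa)'-\sigma^{-2}\A_{d\sigma/dr}\,\kappa .
\]
Multiply by $\sigma_i^2$ and use the variable $t=r/(\epsilon_i\sigma_i^2)$, which is comparable to $r/r_i$. The coefficient of $\partial_t^2$ is $(\epsilon_i\sigma_i)^{-2}\to0$. Also $\bar\xi/\epsilon_i\to1$, $d\sigma/dr\to0$ and $\sigma^2/\sigma_i^2\to2(n-1)t$. Testing against invariant sections, we find that the normalised limit satisfies
\[
\partial_t\kappa=-\frac{\A_0\kappa}{2(n-1)t},\qquad|\kappa|\le C\max(t^{\beta/4},t^{3\beta/4}),
\]
for $0<t<\infty$. Its coefficient along an eigensection with eigenvalue $\alpha$ is a multiple of $t^{-\alpha/(2n-2)}$. This vanishes by (\ref{B2}).

\smallskip
In every case we have a contradiction.
\end{proof}

For $V=\sum_{l\le J}c_lV_l^\epsilon$ we write $\|V\|=\epsilon^{-\beta}\sum|c_l|$. Then $\|V\|_{1,1+\beta}\le C\|V\|$.

\begin{cor}\label{solve}
For small $\epsilon$ and every $S$ with $\|S\|_{0,2+\beta}<\infty$ there are $k$ and $V$ such that
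\[
Pk+\Lie_V\bar g=S,\qquad\|k\|_{2,\beta}+\|V\|\le C\|S\|_{0,2+\beta}.
\]
\end{cor}

\begin{proof}
Apply Proposition \ref{adjoint} with $\omega=\sigma^{-\beta}e^{-\beta|\log\sigma-j|/2}$ and sum over $j$. As $\sum_je^{-\beta|s-j|/2}$ is bounded in $s$, we get
\[
\sum_j\sup_{\Omega_j}\sigma^{-\beta}W|\eta|\le C\Big(\sum_j\sup_{\Omega_j}\sigma^{2-\beta}W|P\eta|+\epsilon^\beta\sum_{l\le J}|\ell_l(\eta)|\Big).
\]
Suppose $\|S\|_{0,2+\beta}=1$. Then $|\int\langle S,\eta\rangle d\mu|$ is at most a constant times the left side. Hence
\[
(P\eta,\ell_1(\eta),\dots,\ell_J(\eta))\longmapsto\int_M\langle S,\eta\rangle\,d\mu
\]
is well defined, and is bounded for the norm on the right side. By the Hahn--Banach theorem it extends with the same bound to all pairs consisting of a continuous compactly supported tensor and a vector in $\R^J$. The extension is given by a tensor-valued measure $k\,d\mu$ and by numbers $c_l=O(\epsilon^\beta)$.

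By construction $Pk+\Lie_V\bar g=S$ as distributions, so $k$ is locally $C^{2,1/2}$. Testing with tensors supported in $\Omega_j'$ gives $\int_{\Omega_j'}|k|\,dV\le Ce^{-\beta j}\,{\rm Vol}\,\Omega_j'$. Now apply Lemma \ref{local}(i).
\end{proof}

\section{\bf Soliton solutions}

We look for a metric $g=\bar g+k$ and use DeTurck's gauge. Put
\[
U^l=g^{ij}\big(\Gamma(g)^l_{ij}-\Gamma(\bar g)^l_{ij}\big),\qquad X={\rm grad}_{\bar g}\,\bar u-U-V .
\]
The linearisation of $2\ric(g)-\Lie_Ug$ is minus the Lichnerowicz Laplacian. So the equation
\begin{equation}\label{LieRS}
2\ric(g)+\Lie_Xg=0
\end{equation}
takes the form
\begin{equation}\label{fixed}
Pk+\Lie_V\bar g=2E+E\circ k+k\circ E+Q(k)-\Lie_Vk .
\end{equation}
Here $Q(k)$ is a sum of contractions of $k\otimes\nabla^2k$, $\nabla k\otimes\nabla k$ and $\Rm\otimes k\otimes k$, with coefficients depending smoothly on $k$. The drift $\nabla\bar u$ does not occur in $Q$, because the Lie derivative along a fixed vector field is linear.

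Write $z=(k,V)$ and $\|z\|=\|k\|_{2,\beta}+\|V\|$, and let $N(z)$ be the right side of (\ref{fixed}). As $\sigma$ is bounded below, for small $z$ and $z'$ we have
\[
\|N(z)-N(z')\|_{0,2+\beta}\le C\big(\epsilon^{(\nu-\beta)/2}+\|z\|+\|z'\|\big)\|z-z'\| .
\]
Let $z_0=0$, and let $z_1$ be given by Corollary \ref{solve} with $S=N(0)$. For $i\ge1$ let $z_{i+1}-z_i$ be given by the same corollary with $S=N(z_i)-N(z_{i-1})$. By (\ref{error}), for small $\epsilon$ this sequence converges geometrically to a solution of (\ref{fixed}) with
\begin{equation}\label{small}
\|k\|_{2,\beta}+\|V\|\le C\epsilon^{(\nu-\beta)/2}.
\end{equation}
The metric $g$ is complete, and it is smooth by elliptic regularity.

It remains to show that $X$ is a gradient. The corresponding question for expanding solitons is treated in \cite{BC}. We now fix $\epsilon$ and allow constants to depend on it.

\begin{lemma}\label{gradient}
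We have $X={\rm grad}_gf$, where $f-\bar u$ and its gradient tend to zero at infinity. Moreover $R+|\nabla f|^2=\epsilon^2$.
\end{lemma}

\begin{proof}
Let $\mathcal D=\Delta_g-X$, acting on functions. The field $U$ cancels the difference of the Christoffel symbols. So, outside the support of $V$,
\[
\mathcal D=g^{ij}\bar\nabla_i\bar\nabla_j-{\rm grad}_{\bar g}\,\bar u .
\]
For large $r$ we have $\bar\Delta\bar u-|\bar\nabla\bar u|^2=-\epsilon^2$. It follows that, for large $r$,
\[
\psi:=\mathcal D\bar u+\epsilon^2=O(r^{-1-\beta/2}),\qquad\mathcal Dr^{-\beta/2}\le-C^{-1}r^{-1-\beta/2}.
\]
Solve $\mathcal Dv_j=-\psi$ on $\{r\le j\}$ with zero boundary values. The barrier $r^{-\beta/2}$ gives $|v_j|\le C(1+\max_K|v_j|)r^{-\beta/2}$ for a fixed compact set $K$. If $\max_K|v_j|$ were unbounded, normalising would produce a nonzero decaying solution of $\mathcal Dv=0$, which is impossible. So a subsequence converges to a solution $v=O(r^{-\beta/2})$. Since $X$ is bounded, interior estimates at unit scale give $\nabla v\to0$. Put $f=\bar u+v$. Then $\mathcal Df=-\epsilon^2$, and $Z=X-{\rm grad}_gf$ tends to zero at infinity.

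In the rest of the proof all operators refer to $g$. Equation (\ref{LieRS}) and the contracted Bianchi identity give $\Delta X=-\ric(X)$. Differentiating $\mathcal Df=-\epsilon^2$ and using (\ref{LieRS}) gives
\[
\Delta\nabla f-\nabla_X\nabla f=-\ric(\nabla f)-\nabla_{\nabla f}X .
\]
Therefore $\Delta Z-\nabla_XZ=-\ric(Z)-\nabla_ZX$. The right side is orthogonal to $Z$, again by (\ref{LieRS}). Thus $\mathcal D|Z|^2=2|\nabla Z|^2\ge0$, and $Z=0$ by the maximum principle. Finally $R+|\nabla f|^2=-\mathcal Df=\epsilon^2$.
\end{proof}

We can now state the main result.

\begin{thm}\label{mainthm}
Let $(M^{n+q+1},g_0)$ be a nondegenerate ALC Ricci-flat manifold. For every sufficiently small $\epsilon>0$ there is a complete steady gradient Ricci soliton $(g_\epsilon,f_\epsilon)$ on $M$ with $R+|\nabla f_\epsilon|^2=\epsilon^2$ and the following properties.
\begin{enumerate}
\item[(i)] As $\epsilon\to0$, the metrics $g_\epsilon$ converge to $g_0$ smoothly on compact sets.
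\item[(ii)] As $r\to\infty$, the metric $g_\epsilon$ is asymptotic to
\[
dr^2+\frac{2(n-1)}{\epsilon}\,r\,h+\theta^2 ,
\]
while $f_\epsilon\sim-\epsilon r$ and $R\sim n\epsilon/(2r)$. In particular the soliton is non-trivial. The distant level sets of $f_\epsilon$ are diffeomorphic to $Y$.
\item[(iii)] If $g_0$ is AC, then $g_\epsilon$ is $\kappa$-noncollapsed at all scales for some $\kappa>0$, and it is not K\"ahler.
\end{enumerate}
If $g_0$ is not flat, infinitely many of these solitons are pairwise non-homothetic.
\end{thm}

\begin{proof}
Parts (i) and (ii) follow from (\ref{small}), Lemma \ref{gradient} and elliptic regularity.

Suppose $q=0$. At infinity $\sigma^{-2}g_\epsilon$ converges in $C^2$ to the cylinder $\R\times(Y,h)$. So a ball of radius $s$ on which $|\Rm|\le s^{-2}$ has $s\le C\sigma$ at its centre, and its volume is at least $\kappa s^{n+1}$. Also, at distant points the least Ricci eigenvalue is simple. This is impossible for a K\"ahler metric.

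Finally, $\epsilon^{-2}\sup|\Rm(g_\epsilon)|$ is a finite homothety invariant. By (i) it tends to infinity with $1/\epsilon$ if $g_0$ is not flat.
\end{proof}

\begin{rmk}\label{sharp}
Suppose that a compact group $G$ acts isometrically on $(M,g_0)$, and acts on the end through an action on $Y$ which preserves the given structure. The whole argument can then be carried out with $G$-invariant tensors and vector fields. Nondegeneracy is needed only for $G$-invariant tensors, and the solitons are $G$-invariant.

In this form the theorem is false without nondegeneracy. The Eguchi--Hanson metric on $T^*S^2$ is AC and $U(2)$-invariant, but by \cite[Theorem 1.1]{DeW} this manifold has no non-trivial noncollapsed steady soliton of cohomogeneity one. Here $n=3$, and the deformation which changes the scale decays like $r^{-4}$.
\end{rmk}

\section{\bf Examples}

For metrics with special holonomy, nondegeneracy reduces to a question about harmonic forms. Cohomology is taken with real coefficients.

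\begin{lemma}\label{forms}
Let $M$ be oriented and ALC with $n\ge4$, and let $p\le n-2$. Let $\alpha$ be a $p$-form in the kernel of the Hodge Laplacian, with $|\alpha|=O(r^{5/4-n})$. Then $\alpha$ is closed and coclosed. It vanishes if $H^p_c(M)=0$. It also vanishes if $q=0$, $p\ge3$ and $\alpha$ is exact.
\end{lemma}

\begin{proof}
The form lies in $L^2$ and $M$ is complete, so $\alpha$ is closed and coclosed. As $p\le n-2$, its restriction to $\{r\}\times Y$ tends to zero as a form on $Y$. On the end we therefore have $\alpha=d\gamma$, where
\[
\gamma=-\int_r^\infty\iota_{\partial_r}\alpha\,dr=O(r^{9/4-n}).
\]
Extending $\gamma$ over $M$, we write $\alpha=\alpha_c+d\gamma$ with $\alpha_c$ closed and compactly supported. The boundary term of $\int d\gamma\wedge*\alpha$ is $O(r^{7/2-n})$. Hence $\int|\alpha|^2=\int\alpha_c\wedge*\alpha$, which is zero if $H^p_c(M)=0$.

If $q=0$ and $p\ge3$, then $*\alpha$ also has degree at most $n-2$. The same argument gives $\int|\alpha|^2=\int\alpha\wedge(*\alpha)_c$, which is zero if $\alpha$ is exact.
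\end{proof}

A parallel bundle map induced by a map of holonomy representations intertwines the Lichnerowicz and Hodge Laplacians \cite{Wa}, \cite{SW}. We use this with $\delta=\frac14$ in Definition \ref{defALC}.

\medskip
\noindent{\bf A. Holonomy $G_2$.}
\medskip

In this case trace-free symmetric tensors embed in $3$-forms. We have $n=6$ if $q=0$, and $n=5$ if $q=1$. By Lemma \ref{forms} and Poincar\'e duality, such a metric is nondegenerate if $H_4(M)=0$. In the AC case it is also nondegenerate if $H^3(M)=0$.

\medskip
\noindent{\bf Example 1.} These conditions cover the three AC metrics of Bryant and Salamon \cite{BS}, on $\Lambda^2_-S^4$, $\Lambda^2_-\C\mathbb{P}^2$ and $S^3\times\R^4$. The first is one of the bundles studied numerically in \cite{BDGW}.

Foscolo, Haskins and Nordstr\"om \cite{FHN} construct ALC metrics with holonomy $G_2$ and $q=1$ on circle bundles over small resolutions of Calabi--Yau cones. They obtain infinitely many simply connected diffeomorphism types. These manifolds have the homotopy type of $3$-complexes, so $H_4=0$. All of them therefore carry steady solitons with cigar-paraboloid ends.

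\medskip
\noindent{\bf B. Calabi--Yau metrics.}
\medskip

Let $M$ be an AC Calabi--Yau manifold of complex dimension $m\ge3$, so that $n=2m-1$. The Hermitian part of a symmetric tensor corresponds to a $(1,1)$-form. The anti-Hermitian part corresponds, through the parallel holomorphic volume form, to an $(m-1,1)$-form. By Lemma \ref{forms}, $M$ is nondegenerate provided that
\begin{equation}\label{CY}
H_{2m-2}(M)=0,\ \text{ and closed $(m-1,1)$-forms of size $O(r^{9/4-2m})$ are exact.}
\end{equation}
We shall use the theorem of Conlon and Hein \cite{CH} that a K\"ahler crepant resolution of a negative weight deformation of a Calabi--Yau cone has an AC Calabi--Yau metric in each K\"ahler class.

\medskip
\noindent{\bf Example 2.} For $p\ge2$ the singularity $xy=z^p-w^p$ is a Calabi--Yau cone \cite{CS}. It has a K\"ahler small resolution, which retracts onto a chain of $p-1$ rational curves. So (\ref{CY}) holds, and we obtain noncollapsed steady solitons in dimension $6$ with any positive second Betti number.

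Condition (\ref{CY}) also holds for Calabi's metric \cite{Ca} on $T^*\C\mathbb{P}^l$ with $l\ge2$, since a $(2l-1,1)$-form restricts to zero on the zero section.

\medskip
\noindent{\bf Example 3.} For integers $a_i\ge2$ consider the Milnor fibre
\[
M(a)=\{z_0^{a_0}+\dots+z_m^{a_m}=1\}\subset\C^{m+1}.
\]

\begin{cor}\label{milnor}
Suppose that $m\ge3$ and
\[
2\le\sum_{i=0}^m\frac1{a_i}<1+\frac m{\max_ia_i}.
\]
Then $M(a)$ carries infinitely many non-homothetic, non-K\"ahler, $\kappa$-noncollapsed steady gradient Ricci solitons, asymptotic to paraboloids over the Brieskorn link.
\end{cor}

\begin{proof}
By Liu, Sano and Tasin \cite{LST}, the link is Sasaki--Einstein whenever $1<\sum1/a_i<1+m/\max a_i$. So $M(a)$ has an AC Calabi--Yau metric by \cite{CH}. It is homotopy equivalent to a wedge of $m$-spheres, so $H_{2m-2}=0$.

Let $d$ be the least common multiple of the $a_i$, and put $w_i=d/a_i$. We compactify $M(a)$ to the K\"ahler orbifold
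\[
\overline M=\Big\{\sum z_i^{a_i}=\zeta^d\Big\}\subset\mathbb{P}(w_0,\dots,w_m,1).
\]
By \cite{Ste}, $H^{m-1,1}(\overline M)$ is the part of the Jacobian ring of degree $2d-\sum w_i-1$. This degree is negative, so the group vanishes.

In an orbifold chart at infinity, $r$ is comparable to a negative power of $|\zeta|$. The metric $r^{-2}g_0$ is uniformly equivalent there to the sum of $|d\zeta/\zeta|^2$ and a smooth metric on the divisor. A closed form as in (\ref{CY}) has norm $O(r^{9/4-m})$ for this cylindrical metric, which is $O(|\zeta|^c)$ for some $c>0$. It is therefore locally integrable on $\overline M$, and its boundary terms on $|\zeta|=t$ tend to zero with $t$. So it extends to a closed current of type $(m-1,1)$, which must be exact. Thus (\ref{CY}) holds and Theorem \ref{mainthm} applies.
\end{proof}

The corollary covers the affine Fermat hypersurfaces of each degree from $2$ to $\frac{m+1}2$. Degree $2$ gives $T^*S^m$ for all $m\ge3$.

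Exotic spheres occur in \cite{BDGW} as factors of products. We can now make one the whole cross-section of a noncollapsed soliton.

\begin{cor}\label{exotic}
In every sufficiently large dimension divisible by $4$ there is a complete $\kappa$-noncollapsed steady gradient Ricci soliton whose distant level sets are homeomorphic but not diffeomorphic to the standard sphere.
\end{cor}

\begin{proof}
Let $m$ be large and even, and let $d$ be the least even integer with $d\ge2\sqrt m$. Take $a=(d-1,d+1,d,\dots,d)$. The inequalities of Corollary \ref{milnor} hold. Each of the first two exponents is coprime to all the others, so the link is a homotopy sphere \cite{Bri}. Its class in the cyclic group $bP_{2m}$ is $\tau/8$ times a generator, where $\tau$ is the signature of $M(a)$.

Put $N=d(d^2-1)$. Zagier's formula (see \cite{BGK}), with the terms $j$ and $2N-j$ combined, reads
\[
\tau=\pm\frac2N\sum_{\substack{0<j<N\\ j\ {\rm odd}}}\cot\frac{\pi j}{2N}\prod_{i=0}^m\cot\frac{\pi j}{2a_i}.
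\]
In absolute value the term with index $j$ is at most $1/j$ times the first term. Unless $j\equiv\pm1\pmod{2d}$ it is at most $3^{1-m}$ times the first term. So the remaining terms together are $O(d^{-1}\log d+3^{-m}N)$ times the first, and $\tau\ne0$ for large $m$.

On the other hand $|\tau|\le\prod(a_i-1)\le(3\sqrt m)^{m+1}$. The formula of Kervaire and Milnor \cite{KM} shows that $|bP_{2m}|\ge|B_m|\ge2\,m!/(2\pi)^m$, where $B_m$ is the Bernoulli number. For large $m$ we thus have $0<|\tau|/8<|bP_{2m}|$, and the link is exotic.
\end{proof}

\end{document}
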